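\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{\bf Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\WF}{\operatorname{WF}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\title{\bf On eigenmaps of closed surfaces into spheres:\\ a converse to Takahashi's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
{\bf Abstract}
\end{center}

In this paper we determine the closed Riemannian surfaces which admit eigenmaps into spheres for infinitely many eigenvalues of the Laplacian. They are exactly the surfaces of constant non-negative curvature. In particular, any other metric is induced by minimal immersions into round spheres for at most finitely many radii, whatever the codimension, and is extremal for at most finitely many eigenvalues.

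For negative Euler characteristic we prove that the bound on the eigenvalue is locally uniform in the metric. Consequently Tian's approximation theorem has no analogue for minimal surfaces in spheres, and almost hyperbolic minimal surfaces in spheres must have large genus.

\medskip
\noindent{\bf Keywords:} Eigenmaps; minimal surfaces in spheres; extremal metrics; geodesic flow.

\section{Introduction}

Families of eigenfunctions with one eigenvalue and constant square sum occur in several parts of geometry. Such a family is called an eigenmap. The coordinates of a minimal submanifold of a sphere form an eigenmap \cite{Ta}, and a metric which is extremal for an eigenvalue in its conformal class carries one \cite{EI}. The classical source of examples is symmetry. A compact homogeneous space has an eigenmap for each non-zero eigenvalue, and by Takahashi's theorem \cite{Ta} these maps are minimal immersions if the isotropy representation is irreducible. Which manifolds admit eigenmaps is an old problem (see for example \cite{Ch}, \cite{LS}, \cite{Ma} and the references given there).

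A single eigenmap does not force any symmetry, as the many closed minimal surfaces in spheres show. The natural converse to Takahashi's theorem is therefore the following question: which metrics have eigenmaps for \emph{infinitely many} eigenvalues? To our knowledge this has been open even for surfaces. Cheng \cite{Ch} characterized the round two-sphere by an eigenmap for the first eigenvalue (see also \cite{BM}). Wang, Wyman and Xi \cite{WWX} proved that a closed surface is homogeneous if the square sum of an orthonormal basis of \emph{every} eigenspace is constant. They obtain constant curvature from the heat kernel, which requires the whole spectrum and whole eigenspaces. Here we answer the question for all closed surfaces. The eigenvalues may be arbitrarily sparse, and the eigenmaps may use any part of their eigenspaces.

A related question concerns approximation. After rescaling, every metric on a closed Riemann surface is a smooth limit of metrics induced by holomorphic, hence minimal, embeddings into complex projective spaces \cite{Ti}, \cite{Ze2}. In spheres there is no minimal surface of constant negative curvature \cite{Br}. On the other hand, Ancona, Labourie, Roig-Sanchis and Toulisse \cite{ALRT}, following Song \cite{So}, found closed minimal surfaces in spheres whose curvature converges smoothly to a negative constant. One may ask whether this can happen in a fixed genus if the area is allowed to grow. We show that it cannot.

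Section 2 collects the notation and the results which we quote. In Section 3 we state the two main theorems and illustrate their hypotheses by examples.

Section 4 deals with non-positive Euler characteristic. A sequence of eigenmaps defines a measure which is invariant under the geodesic flow, and we show that no geodesic in its support crosses itself. The positive part of the Fourier series of this measure is again invariant. It provides a first integral on the complement of the support, and this is possible only for flat metrics.

In Section 5 we turn to the two-sphere. There every eigenmap extends rationally to the complexified surface. It turns out that infinitely many eigenmaps force each polar curve of the metric to be the graph of an isometry, and this determines the metric.

Section 6 contains the applications to extremal metrics and to minimal surfaces. The proof of one microlocal lemma is deferred to the appendix.

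{\it All surfaces are connected and all metrics are smooth and positive definite. No bound on the dimension of the target spheres is assumed anywhere.}

\section{Basic notation and known results}

\subsection{Eigenmaps}

We use the non-negative Laplacian $\Delta=\Delta_g$ and write $K$ for the Gauss curvature.

\begin{definition}
An {\em eigenmap} of $(M,g)$ with eigenvalue $\lambda>0$ is a smooth map $\phi=(\phi^1,\dots,\phi^N):M\to\R^N$ such that
$$\Delta\phi=\lambda\phi,\qquad |\phi|^2=1 .$$
It is called {\em minimal} if moreover $\sum_i d\phi^i\otimes d\phi^i=\frac{\lambda}{2}g$. We denote by $\Lambda(g)$ the set of all $\lambda$ for which an eigenmap exists.
\end{definition}

Eigenmaps are the harmonic maps into spheres with constant energy density $|d\phi|^2=\lambda$. Minimal eigenmaps are the isometric minimal immersions of $(M,\frac{\lambda}{2}g)$ into unit spheres \cite{Ta}. Eigenmaps lift to Riemannian coverings.

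\begin{theorem}\label{thm-bryant}{\rm (\cite[Theorem 2.3]{Br})}
A surface of constant negative curvature, complete or not, has no isometric minimal immersion into a round sphere of finite dimension.
\end{theorem}

\subsection{Harmonic two-spheres}

Let $(\cdot,\cdot)$ be the complex bilinear extension of the Euclidean scalar product.

\begin{theorem}\label{thm-calabi}{\rm (\cite{Ca})}
Let $\phi$ be a conformal minimal immersion of $\C\cup\{\infty\}$ into a unit sphere, not contained in a smaller great sphere. Then the sphere has even dimension $2n$. The vectors $\partial_{\bar z}^j\phi$, $j\ge1$, span at generic points a holomorphic subbundle $W$ of rank $n$, which is isotropic for $(\cdot,\cdot)$, and $\C^{2n+1}=W\oplus\overline W\oplus\C\phi$ is an orthogonal sum.
\end{theorem}

Every harmonic two-sphere is weakly conformal, so this applies to all eigenmaps of a metric $g=\gamma|dz|^2$ on $S^2$. Let $s(z)$ be the Pl\"ucker image of $W$, written as a vector of polynomials without common zero. Put
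$$P(z,w)=\sum_j s_j(z)\,\bar s_j(w),$$
where $\bar s_j$ is the polynomial with the conjugate coefficients. Thus $P(z,\bar z)=|s(z)|^2>0$.

\begin{lemma}\label{lem-rational}
For an eigenmap $\phi$ of $(S^2,\gamma|dz|^2)$ with eigenvalue $\lambda$ we have
\begin{equation}\label{eq-P}
\partial_z\partial_{\bar z}\log P(z,\bar z)=\frac{\lambda}{4}\gamma ,
\end{equation}
and the components of $P(z,\bar z)\phi$ are polynomials in $z$ and $\bar z$.
\end{lemma}

\begin{proof}
The left side of \eqref{eq-P} is the squared norm of the second fundamental form of $W$. From $\phi_{z\bar z}=-\frac\lambda4\gamma\phi$ we obtain $\partial_zW\subset W\oplus\C\phi$. For a section $v$ of $W$ we have $(v_z,\phi)=-(v,\phi_z)$. Since $\phi_{\bar z}\in W$, the squared norm in question is $|\phi_z|^2=\lambda\gamma/4$. By the orthogonal decomposition, $\phi$ is a constant multiple of $*(s\wedge\bar s)/|s|^2$.
\end{proof}

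\subsection{Geodesic flows and wave front sets}

We identify vectors and covectors by the metric and write $G^t$ for the geodesic flow on the unit tangent bundle $SM$. We say that a geodesic {\em crosses itself} if it passes through some point with two linearly independent velocities.

\begin{theorem}\label{thm-flows}
{\rm (1) (\cite{Ho1})} A metric without conjugate points on the two-torus is flat.

{\rm (2) (\cite{Eb})} The geodesic flow of a closed orientable surface of genus at least two without conjugate points has a dense orbit.

{\rm (3) (\cite{Ho2})} The geodesic flow of a complete orientable hyperbolic surface of finite area has a dense orbit.
\end{theorem}

On an oriented surface let $X$ be the generator of $G^t$, let $V=\partial_\theta$ be the generator of the rotation of the fibres, and put $X_\perp=[X,V]$. Then $[X,X_\perp]=-KV$. Moreover $X=\eta_++\eta_-$, where $\eta_\pm$ shifts the Fourier degree in $\theta$ by $\pm1$. On functions of a fixed degree, $\eta_-$ is a Cauchy--Riemann operator on $M$, hence elliptic \cite{GK}.

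We use the semiclassical calculus of \cite{Zw} and \cite[Appendix E]{DZ}, along a sequence $h=h_n\to0$, and write $\WF$ for the semiclassical wave front set. We need elliptic regularity, propagation of singularities, defect measures, the WKB construction, and the microlocal invertibility of elliptic Fourier integral operators. These results are local, and their estimates are uniform when the coefficients converge smoothly. They will therefore be applied to convergent sequences of metrics as well.

\section{Surfaces with infinitely many eigenmaps}

\subsection{The main results}

\begin{theorem}\label{thm-main}
Let $(M,g)$ be a closed surface. Then $\Lambda(g)$ is infinite if and only if $g$ has constant non-negative curvature.
\end{theorem}

If $\chi(M)\le0$, the metric may vary along with the eigenvalue.

\begin{theorem}\label{thm-limit}
Let $M$ be a closed surface with $\chi(M)\le0$, and let $g_n$ be metrics converging to a metric $g$ in $C^\infty$. If there are $\lambda_n\in\Lambda(g_n)$ with $\lambda_n\to\infty$, then $\chi(M)=0$ and $g$ is flat.
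\end{theorem}

The ``if'' part of Theorem \ref{thm-main} is Example \ref{ex-const} below. For the ``only if'' part note that an infinite set of eigenvalues is unbounded. In both theorems we may pass to the orientation cover. This leaves two cases:

1. $M$ is orientable and $\chi(M)\le0$. Here Theorem \ref{thm-main} is the case $g_n=g$ of Theorem \ref{thm-limit}, which is proved in Section 4.

2. $M=S^2$. This case is treated in Section 5.

\subsection{Examples}

\begin{example}\label{ex-const}
On the round $S^2$ and $\R P^2$ an orthonormal basis of any non-constant eigenspace is, up to a constant factor, an eigenmap. A flat torus or Klein bottle has a non-constant map $\psi$ to the unit circle of $\C$ which is locally of the form $e^{i\ell}$ with $\ell$ affine. All powers $\psi^k$, $k\ge1$, are eigenmaps. The Klein bottle shows that ``constant curvature'' cannot be replaced by ``homogeneous'' in Theorem \ref{thm-main}.
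\end{example}

\begin{example}
Pull back the round metric by a branched covering $M\to S^2$. The spherical harmonics then give eigenmaps for infinitely many eigenvalues, in any genus. So cone points have to be excluded. Likewise $N\times S^1$ has infinitely many eigenmaps for every closed Riemannian manifold $N$, so Theorem \ref{thm-main} is special to dimension two.
\end{example}

\section{Surfaces of non-positive Euler characteristic}

\subsection{The limit measure}

For one of the applications we need to allow non-compact limits. Throughout this section we make the following assumption.

\medskip
\noindent $(*)$ {\it $(M,g)$ is a complete oriented surface. On an increasing sequence of open sets exhausting $M$ we are given metrics $g_n$ and eigenmaps $\phi_n$ of $g_n$ with eigenvalues $h_n^{-2}\to\infty$. The $g_n$ converge to $g$ smoothly on compact sets.}
\medskip

We usually omit the index $n$. Put $L=h^2\Delta_{g_n}-1$ and
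$$\Pi(x,y)=\sum_i\phi^i(x)\phi^i(y).$$
Then $|\Pi|\le1$, and
\begin{equation}\label{eq-Pi}
L_x\Pi=L_y\Pi=0,\qquad \Pi(x,y)=\Pi(y,x),\qquad \Pi(x,x)=1 .
\end{equation}
After passing to a subsequence there is a positive Radon measure $\mu$ on $T^*M$ with
\begin{equation}\label{eq-mu}
\int a\,d\mu=\lim_{n\to\infty}\sum_i\langle \operatorname{Op}_h(a)\phi^i,\phi^i\rangle_{L^2},\qquad a\in C_c^\infty(T^*M).
\end{equation}
The usual proofs for defect measures involve only the sum of the local $L^2$-norms squared of the $\phi^i$, which is bounded. Hence $\mu$ is supported on $SM$ and is invariant under $G^t$. It is invariant under $v\mapsto-v$, since the $\phi^i$ are real. Its projection to $M$ is the area measure, since $|\phi|^2=1$.

By \eqref{eq-Pi} and ellipticity, $\Pi$ is microlocalized to $SM\times SM$. By propagation of singularities, $\WF(\Pi)$ is invariant under the geodesic flow in each of the two factors separately. The condition on the diagonal enters through the next lemma.

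\begin{lemma}\label{lem-diag}
If $\xi_1,\xi_2\in S_{x_0}M$ are linearly independent, then $(x_0,\xi_1;x_0,\xi_2)\notin\WF(\Pi)$.
\end{lemma}

\begin{proof}
See Section 7.
\end{proof}

\begin{theorem}\label{thm-simple}
No geodesic in $\supp\mu$ crosses itself.
\end{theorem}

\begin{proof}
Let $v\in\supp\mu$. The sum in \eqref{eq-mu} is the integral of $\Pi$ against the Schwartz kernel of $\operatorname{Op}_h(a)$. The wave front set of this kernel lies in $\{(v',-v'):v'\in\supp a\}$. Since $\Pi$ is real, $\WF(\Pi)$ is invariant under changing the signs of both covectors. So if $(v,-v)\notin\WF(\Pi)$, the sum would be $O(h^\infty)$ for all $a$ supported near $v$. This contradicts $v\in\supp\mu$.

Thus $(v,-v)\in\WF(\Pi)$, and the invariance in each factor gives
$$(G^tv,-G^{t'}v)\in\WF(\Pi)\qquad\hbox{for all }t,t'\in\R .$$
By Lemma \ref{lem-diag}, the vectors $G^tv$ and $G^{t'}v$ are parallel whenever they have the same base point.
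\end{proof}

That geodesic loops produce oscillations of spectral kernels on the diagonal is well known, and it is also used in \cite{WWX}. The point of Theorem \ref{thm-simple} is that on a surface these oscillations cannot cancel, however the eigenfunctions are chosen.

\subsection{A first integral}

Put $\Omega=SM\setminus\supp\mu$. This is an open set, invariant under the flow. The function $f$ below is the fibrewise Hilbert transform of $\mu$. Its invariance is a case of the commutator formula of Pestov and Uhlmann \cite{PU}; we include the short argument.

\begin{lemma}\label{lem-integral}
There is a continuous function $f:\Omega\to\R$ which is constant along geodesics and for which $Vf$ is continuous and negative. Moreover, no geodesic in $\Omega$ has conjugate points.
\end{lemma}

\begin{proof}
Write $\mu=\mu_x\,dA(x)$ with probability measures $\mu_x$ on the fibres, and put
$$u_k(x,\theta)=\int e^{ik(\theta-\theta')}\,d\mu_x(\theta').$$
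Then $u_0=1$, $u_{-k}=\bar u_k$, and $u_k=0$ for odd $k$. The invariance of $\mu$ means that
\begin{equation}\label{eq-modes}
\eta_+u_k+\eta_-u_{k+2}=0\qquad\hbox{for all }k .
\end{equation}
By ellipticity and induction all $u_k$ are smooth. Hence $\mu_x$ can be defined for every $x$ so that it depends weakly continuously on $x$. If $a\ge0$ is continuous with compact support in $\Omega$, then $x\mapsto\int a\,d\mu_x$ is continuous and has integral zero. So $\supp\mu_x\subset\supp\mu$ for every $x$.

Consider the distribution $u_+=\sum_{k>0}u_k$. Since $\eta_-u_2=-\eta_+u_0=0$, equation \eqref{eq-modes} gives
$$Xu_+=\eta_-u_2+\sum_{k\ge2}(\eta_+u_k+\eta_-u_{k+2})=0 .$$
Put $f=2\operatorname{Im}u_+$. Then $Xf=0$, and on $\Omega$
$$f=\int\cot\frac{\theta-\theta'}2\,d\mu_x(\theta'),\qquad
Vf=-\frac12\int\frac{d\mu_x(\theta')}{\sin^2\frac{\theta-\theta'}2}<0 .$$
Both functions are continuous on $\Omega$. Finally, $Xf=0$ implies
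$$X^2Vf=XX_\perp f=-K\,Vf$$
in the sense of distributions. As $Vf$ is continuous, this equation holds along each orbit in $\Omega$. So the Jacobi equation along such an orbit has a solution without zeros. By Sturm's theorem there are no conjugate points.
\end{proof}

\begin{corollary}\label{cor-dense}
Under the assumption $(*)$ the geodesic flow of $g$ has no dense orbit.
\end{corollary}

\begin{proof}
A dense orbit comes arbitrarily close to two orthogonal vectors at one point. Hence it crosses itself, and it lies in $\Omega$ by Theorem \ref{thm-simple}. Then $f$ is constant on $\Omega$, which contradicts $Vf<0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-limit}}

Let $M$ be closed and oriented with $\chi(M)\le0$. It suffices to show that $g$ has no conjugate points. Indeed, Corollary \ref{cor-dense} and Theorem \ref{thm-flows}(2) then exclude $\chi(M)<0$, and Theorem \ref{thm-flows}(1) shows that $g$ is flat.

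Let $C\subset SM$ be the set of vectors whose geodesic contains a pair of conjugate points. It is open and invariant. By Lemma \ref{lem-integral} we have $C\subset\supp\mu$, so no geodesic in $C$ crosses itself. We assume $C\ne\emptyset$ and derive a contradiction.

(1) Let $v\in C$. Choose an interval $[a,b]$ whose interior contains $0$ and a pair of conjugate times. Use Fermi coordinates $(t,y)$ along the geodesic of $v$, and let $\Sigma\subset C$ be a small neighbourhood of $v$ among the unit vectors based on the segment $t=0$. It is transversal to the flow.

The geodesics starting in $\Sigma$ are graphs $y(t)$ over $[a,b]$. The difference $w$ of two different ones is a non-zero solution of a linear equation
$$w''+\alpha w'+\beta w=0,$$
where $\alpha$ and $\beta-K$ are uniformly small if $\Sigma$ is small. This equation has a solution with two zeros in $(a,b)$, because the Jacobi equation has one. By Sturm's separation theorem $w$ has a zero, and this zero is simple. So the two geodesics intersect transversally. Consequently {\it no orbit meets $\Sigma$ in two different points.}

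(2) By Poincar\'e's theorem $C$ contains a recurrent vector. By (1) it is periodic, say with period $\ell>0$. Put
$$Y=\{v\in C:G^\ell v=v\}.$$
Let $v\in Y$ and choose $\Sigma$ as in (1). Each vector of $\Sigma$ near $v$ returns to $\Sigma$ at a time near $\ell$, and by (1) it returns to itself. We obtain a smooth family of closed geodesics. Their length is constant by the first variation formula. Hence $Y$ is open.

(3) It follows that $dG^\ell=\mathrm{id}$ on $Y$, and by continuity on $\overline Y$. Along a geodesic starting in $\overline Y$, a Jacobi field which vanishes at time $0$ therefore vanishes at time $\ell$. So $\overline Y\subset C$, and $Y$ is closed.

Thus $Y=SM$, and every geodesic has a conjugate point at time $\ell$. Then the universal cover of $M$ has diameter at most $\ell$. This contradicts $\chi(M)\le0$. \qed

\section{The two-sphere}

\subsection{The basic setting}

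Let $g=\gamma|dz|^2$ be a metric on $S^2$ for which $\Lambda(g)$ is infinite. After rescaling $g$ we have $4\in\Lambda(g)$. We fix an eigenmap with this eigenvalue, and let $s$ and $P$ be as in Section 2.2. After a unitary change of coordinates and omitting zero components, the components $s_1,\dots,s_d$ are linearly independent.

By \eqref{eq-P}, the map $[s]:S^2\to\C P^{d-1}$ induces a constant multiple of $g$. In particular it is an immersion. Its image $\mathcal C$ is an irreducible curve which spans $\C P^{d-1}$. The induced map from $S^2$ to the normalization of $\mathcal C$ is unramified, hence an isomorphism. So $[s]$ is injective outside a finite set.

Replacing $\bar z$ by an independent variable $w$, we extend $\gamma$ to the rational function
$$\gamma(z,w)=\partial_z\partial_w\log P(z,w).$$
Since $P(z,\bar z)>0$, no factor of $P$ depends on one variable only. Let $Z$ be an irreducible component of $\{P=0\}$, of multiplicity $m$. Near a generic point, $Z$ is a graph $w=S(z)$ with $S'\ne0$. In the coordinates $p=z$, $q=S^{-1}(w)$ we have
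$$\tilde P(p,q):=P(p,S(q))=(p-q)^mH(p,q),$$
where $H$ is holomorphic and has no zeros. Put
$$x=p-q,\qquad t=p+q,\qquad b=\frac1m\,\partial_p\partial_q\log H=\sum_{i\ge0}b_i(t)x^i .$$

Now let $\phi$ be an eigenmap with an arbitrary eigenvalue $\lambda\in\Lambda(g)$. By Lemma \ref{lem-rational} it extends to a rational function of $(z,w)$. Its poles lie in the polar set of $\gamma$, by \eqref{eq-P} applied to $\phi$. The equations of an eigenmap continue analytically to
\begin{equation}\label{eq-complex}
\phi_{xx}-\phi_{tt}=\kappa\Big(\frac1{x^2}+b\Big)\phi,\qquad(\phi,\phi)=1,\qquad\kappa=\frac{m\lambda}4 .
\end{equation}

\subsection{The claim}

{\em Claim:} $Z=\{w=\overline{T(z)}\}$, where $T$ is an anti-holomorphic involution of $S^2$ which has no fixed points and is an isometry of $g$.

\medskip
Let us first see that the claim finishes the proof of Theorem \ref{thm-main}. An anti-holomorphic involution without fixed points extends to a point reflection of hyperbolic three-space. The product of two different point reflections is a translation. It has an attracting fixed point on $S^2$, so it is not an isometry of $g$. Hence all components of $\{P=0\}$ lead to the same $T$.

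We choose the coordinate $z$ such that $T(z)=-1/\bar z$. Then $P$ is a constant multiple of $(1+zw)^m$, and $\gamma=m(1+|z|^2)^{-2}$. So $g$ is round.

\medskip
The proof of the claim has three steps.

{\bf Step 1:} The function $b$ is even in $x$.

{\bf Step 2:} $Z$ is the graph of an anti-holomorphic automorphism $T$ without fixed points, which is induced by an antilinear map of $\C^d$.

{\bf Step 3:} This antilinear map is a multiple of an antiunitary one, and $T$ is an isometric involution.

\medskip
Step 1 is related to the conditions for trivial monodromy at a pole in \cite{DG}, and to the role of evenness for asymptotically hyperbolic metrics in \cite{Gu}.

\subsection{Proof of Step 1}

Write $\phi=x^{-k}\sum_{l\ge0}a_l(t)x^l$ with $k\in\mathbb Z$ and $a_0\not\equiv0$. From \eqref{eq-complex} we obtain $\kappa=k(k+1)$. The equation $(\phi,\phi)=1$ excludes $k<0$, so $k\ge1$. Note that $k$ is unbounded as $\lambda$ runs through $\Lambda(g)$. Comparing coefficients gives
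\begin{equation}\label{eq-rec}
l(l-2k-1)\,a_l=a_{l-2}''+\kappa\sum_{i\ge0}b_i\,a_{l-2-i},
\end{equation}
where $a_l=0$ for $l<0$.

For $1\le l\le2k$ the factor on the left is negative. So for $l\le 2k$ we have $a_l=D_la_0$ with a scalar differential operator $D_l$ in the variable $t$. If $l$ is even, $D_l$ has order $l$, and its leading coefficient is a real constant $\alpha_l$ of sign $(-1)^{l/2}$. If $l$ is odd, $D_l$ has order less than $l$.

(1) {\it The vectors $a_0,a_0',\dots,a_0^{(2k)}$ are linearly independent at generic $t$.}

Let $r\le\infty$ be the first index for which $e=(a_0^{(r)},a_0^{(r)})$ does not vanish identically. By differentiation,
\begin{equation}\label{eq-gram}
(a_0^{(i)},a_0^{(i')})=0\ \hbox{ if }i+i'<2r,\qquad(a_0^{(i)},a_0^{(i')})=(-1)^{i-r}e\ \hbox{ if }i+i'=2r .
\end{equation}
For $l\le2k$ consider the coefficient of $x^{l-2k}$ in $(\phi,\phi)$. It vanishes if $l<2r$. If $l=2r$, it equals
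$$(-1)^re\sum_{i=0}^{r}\alpha_{2i}\,\alpha_{2r-2i}.$$
This is not zero, since all terms of the sum have the same sign. Therefore $(\phi,\phi)=1$ forces $r=k$. By \eqref{eq-gram} the Gram matrix of $a_0,\dots,a_0^{(2k)}$ vanishes above its antidiagonal and has the entries $\pm e$ on it. This proves (1).

(2) Assume that $b$ is not even. Let $j$ be the least odd index with $b_j\not\equiv0$, and choose $\lambda$ such that $2k-1\ge j$. By \eqref{eq-rec} we have $a_l=0$ for odd $l\le j$.

For odd $l$ with $j+2\le l\le2k-1$, induction shows that $D_l$ has order at most $l-j-2$. The coefficient of $\partial_t^{\,l-j-2}$ is $\beta_lb_j$, where
$$l(l-2k-1)\,\beta_l=\beta_{l-2}+\kappa\,\alpha_{l-j-2},\qquad\beta_j=0 .$$
Indeed, the terms of \eqref{eq-rec} with $i\ne j$ have lower order or vanish. Again by induction, $\beta_l$ has the sign $(-1)^{(l-j)/2}$, because the two terms on the right never have opposite signs.

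For $l=2k+1$ the left side of \eqref{eq-rec} is zero. We obtain a scalar differential equation
$$\big(\beta_{2k-1}+\kappa\,\alpha_{2k-1-j}\big)\,b_j\,a_0^{(2k-1-j)}+\hbox{lower derivatives of }a_0=0 .$$
The constant in brackets is not zero, by the same comparison of signs. This contradicts (1). Hence $b$ is even.

\subsection{Proof of Step 2}

The map $x\mapsto-x$ exchanges $p$ and $q$. So Step 1 says that
$$\partial_p\partial_q\log\frac{H(p,q)}{H(q,p)}=0 .$$
The quotient is therefore a product of a function of $p$ and a function of $q$. It equals $1$ for $p=q$, so it has the form $A(p)/A(q)$. With $\varepsilon=(-1)^m$ we obtain
$$\tilde P(p,q)/A(p)=\varepsilon\,\tilde P(q,p)/A(q).$$
Put $u(p)=s(p)/A(p)$ and $v(p)=\bar s(S(p))$. Then
\begin{equation}\label{eq-uv}
u(p)^tv(q)=\varepsilon\,u(q)^tv(p).
\end{equation}
The values of $u$ span $\C^d$, and so do those of $v$. Choose $d$ values of $q$ for which the $u(q)$ form a basis. Then \eqref{eq-uv} shows that $v(p)=Ju(p)$ with a constant matrix $J$. This matrix is invertible, and \eqref{eq-uv} gives $J^t=\varepsilon J$.

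Consider the antilinear map $\mathcal Jy=\overline{Jy}$. It sends the line $[s(z)]$ to the line $[s(\overline{S(z)})]$. So it maps an open piece of $\mathcal C$ into $\mathcal C$, and hence $\mathcal C$ onto itself. It lifts to an anti-holomorphic automorphism $T$ of the normalization $S^2$:
$$[s]\circ T=\mathcal J\circ[s].$$
Since $[s]$ is injective outside a finite set, $T(z)=\overline{S(z)}$ wherever $S$ is defined. As $Z$ is irreducible, it follows that $Z=\{w=\overline{T(z)}\}$.

The equation $P(z,\overline{T(z)})=0$ says that the lines $[s(z)]$ and $[s(T(z))]$ are orthogonal for the Hermitian product. By continuity this holds on all of $S^2$. Hence $T$ has no fixed point.

\subsection{Proof of Step 3}

The M\"obius transformation $T^2$ is conjugate to a rotation. Indeed, if $T^2\ne\mathrm{id}$, then $T$ permutes the fixed points of $T^2$ and fixes none of them. So there are two, and in a suitable coordinate $T(z)=c/\bar z$. Then $T^2(z)=(c/\bar c)z$. In particular, every point of $S^2$ is recurrent under $T^2$.

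On the other hand,
$$\mathcal J^2=\bar JJ=\varepsilon J^*J ,$$
and $J^*J$ is a positive definite Hermitian matrix. Under its iterates every point of $\C P^{d-1}$ converges to an eigenline. So every recurrent point is an eigenline, and this applies to all points of $\mathcal C$. Since $\mathcal C$ is connected and spans $\C P^{d-1}$, the matrix $J^*J$ is scalar.

Thus $T^2=\mathrm{id}$, and $\mathcal J$ preserves the Fubini--Study metric. Hence $T$ is an isometry of $g$. This proves the claim and completes the proof of Theorem \ref{thm-main}. \qed

\begin{remark}
Zelditch \cite{Ze1} studied metrics whose eigenvalue multiplicities have maximal growth, and showed that their eigenspaces define asymptotically minimal maps into spheres. Our argument needs exact eigenmaps. It does not decide whether such a metric on $S^2$ is round.
\end{remark}

\section{Applications}

\subsection{Extremal metrics}

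Let $\lambda_k(g)$ be the $k$-th non-zero eigenvalue, counted with multiplicity. Following \cite{EI}, we call $g$ {\em conformally extremal} for $\lambda_k$ if the following holds along every analytic conformal deformation of $g$ with constant area: the product of the two one-sided derivatives of $\lambda_k$ at $g$ is non-positive.

El Soufi and Ilias \cite{EI} proved that this implies $\lambda_k(g)\in\Lambda(g)$. They also proved the converse when $\lambda_k(g)>\lambda_{k-1}(g)$. Since eigenvalues have finite multiplicity, Theorem \ref{thm-main} gives

\begin{corollary}
A metric on a closed surface is conformally extremal for infinitely many $\lambda_k$ if and only if it has constant non-negative curvature.
\end{corollary}

\subsection{Minimal surfaces in spheres}

\begin{corollary}
Let $M$ be closed with $\chi(M)<0$, and give the space of metrics the $C^\infty$ topology.

{\rm (1)} Every metric has a neighbourhood $\mathcal U$ with the following property. The minimal surfaces in unit spheres whose metric is homothetic to an element of $\mathcal U$ have bounded area, and they span spheres of bounded dimension.

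{\rm (2)} The metrics which admit an eigenmap form a closed and nowhere dense set. The same holds for minimal eigenmaps.

{\rm (3)} No hyperbolic metric is a limit of rescaled metrics of minimal immersions of $M$ into spheres.
\end{corollary}

\begin{proof}
By Theorem \ref{thm-limit}, every $g$ has a neighbourhood on which the sets $\Lambda(g')$ have a common upper bound. By the min-max principle the corresponding multiplicities are bounded too, after shrinking the neighbourhood. This gives (1).

If $g_n\to g$ and the $g_n$ admit eigenmaps, we may therefore take these in a fixed sphere. Their eigenvalues are bounded above, and bounded below by $\lambda_1(g_n)\to\lambda_1(g)>0$. By elliptic estimates a subsequence converges smoothly to an eigenmap of $g$. The limit is minimal if the maps in the sequence are. So both sets in (2) are closed.

An eigenmap requires a multiple eigenvalue, while metrics with simple spectrum are dense \cite{Uh}. This proves (2). Part (3) follows from (2) and Theorem \ref{thm-bryant}.
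\end{proof}

In the last application the conformal structures may degenerate, and the curvature of the minimal surfaces may tend to zero.

\begin{corollary}
Let $\Sigma_n$ be closed minimal surfaces immersed in unit spheres. Suppose that the induced metrics have the form $c_ng_n$ with constants $c_n>0$, where
$$\|K_{g_n}+1\|_{C^k(g_n)}\to0\qquad\hbox{for every }k .$$
Then $\chi(\Sigma_n)\to-\infty$.
\end{corollary}

\begin{proof}
Suppose that $\chi(\Sigma_n)$ is bounded along a subsequence. We may assume that the $\Sigma_n$ are oriented. By Gauss--Bonnet the areas of the $g_n$ are bounded. By the Margulis lemma there are base points at which the injectivity radius is bounded below. By Cheeger--Gromov compactness, a subsequence converges smoothly in the pointed sense to a complete oriented hyperbolic surface $(M,g)$ of finite area.

The immersions are minimal eigenmaps of $g_n$ with eigenvalues $2c_n$. These are bounded above by Corollary \ref{cor-dense} and Theorem \ref{thm-flows}(3). They are bounded away from zero, because a closed minimal surface in a unit sphere has area at least $4\pi$. So we may assume $2c_n\to\lambda>0$.

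By elliptic estimates, a subsequence of the kernels $\Pi_n$ converges smoothly on compact sets to a symmetric positive semi-definite kernel $\Pi$ on $M\times M$. It satisfies $|\Pi|\le1$ and $\Delta_x\Pi=\lambda\Pi$. On the diagonal we have $\Pi=1$ and $d_xd_y\Pi=\frac\lambda2g$.

The functions $\Pi(\cdot,y)$ are $L^2$-eigenfunctions. The $L^2$-eigenspaces of a hyperbolic surface of finite area have finite dimension \cite{Iw}. Hence $\Pi(x,y)=\sum_{i=1}^N\phi^i(x)\phi^i(y)$ for some finite $N$, and $\phi$ is a minimal eigenmap of $g$. This contradicts Theorem \ref{thm-bryant}.
\end{proof}

\begin{remark}
The bounds in this section are not effective. We also do not know whether convergence of the curvature in $C^0$ would suffice in the last corollary.
\end{remark}

\section{Appendix: Proof of Lemma \ref{lem-diag}}

The idea is that a covector $\zeta$ with $0<|\zeta|<2$ is a sum of two unit covectors in only one way, up to their order. So the oscillation of $\Pi(x,x)$ with frequency $\xi_1+\xi_2$ determines $\Pi$ microlocally near $(x_0,\xi_1;x_0,\xi_2)$.

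(1) Choose coordinates $x=(t,s)$ on a small neighbourhood $U$ of $x_0=(0,0)$, such that the geodesics of $\xi_1$ and $\xi_2$ are transversal to $\{t=0\}$. Let $\sigma_j$ be the $ds$-component of $\xi_j$. For $\sigma$ near $\sigma_j$ let $S_j(x,\sigma)$ solve
$$|d_xS_j|_{g_n}=1,\qquad S_j(0,s,\sigma)=s\sigma .$$
We take the branch for which $d_xS_j(x_0,\sigma_j)\to\xi_j$. These functions converge smoothly as $n\to\infty$, and canonical relations below refer to the limit.

Microlocally near $(x_0,\xi_j)$, and up to $O(h^\infty)$, the operator $L$ is an elliptic operator composed with a first order operator $hD_t-Q_j(t,s,hD_s)$. The WKB solution operator of the latter \cite[Chapter 10]{Zw} has the form
$$E_jf(x)=\frac1{2\pi h}\iint e^{\frac ih(S_j(x,\sigma)-s'\sigma)}\,a_j(x,\sigma;h)\,f(s')\,ds'\,d\sigma .$$
Here $a_j$ is elliptic at $(x_0,\sigma_j)$, and we cut it off to a small neighbourhood of this point.

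For a solution $u$ of $Lu=0$, let $f_j(u)$ be the restriction to $t=0$ of a microlocal cutoff of $u$ near $(x_0,\xi_j)$. Its $L^2$-norm is $O(h^{-1/2})\|u\|_{L^2(U)}$. By Duhamel's formula there is a microlocal cutoff $B_j$, elliptic at $(x_0,\xi_j)$ and independent of $u$, such that
\begin{equation}\label{eq-wkb}
\|B_j(u-E_jf_j(u))\|_{L^2}=O(h^\infty)\,\|u\|_{L^2(U)} .
\end{equation}

(2) Put
$$F=\sum_if_1(\phi^i)\otimes f_2(\phi^i),\qquad\Pi'=(E_1\otimes E_2)F .$$
Since $\sum_i\|\phi^i\|_{L^2(U)}^2$ is bounded, $\|F\|_{L^2}=O(h^{-1})$. For the same reason \eqref{eq-wkb} gives $(B_1\otimes B_2)(\Pi-\Pi')=O(h^\infty)$. Writing $\rho=(x_0,\xi_1;x_0,\xi_2)$, we obtain
\begin{equation}\label{eq-same}
\rho\notin\WF(\Pi-\Pi').
\end{equation}
The kernel $\Pi'$ is microlocalized to a small neighbourhood of $\rho$ in $SM\times SM$. We may assume that this neighbourhood does not contain $\rho^*=(x_0,\xi_2;x_0,\xi_1)$. Put
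$$R(x,y)=\Pi(x,y)-\Pi'(x,y)-\Pi'(y,x).$$
Then $R$ is microlocalized to $SM\times SM$. By \eqref{eq-same} and the symmetry of $\Pi$, neither $\rho$ nor $\rho^*$ belongs to $\WF(R)$.

(3) Restriction to the diagonal adds the two covectors:
$$\WF\big(R(x,x)\big)\subset\{(x,\xi+\xi'):(x,\xi;x,\xi')\in\WF(R)\}.$$
The covector $\zeta=\xi_1+\xi_2$ is not zero, and $\rho$, $\rho^*$ are the only pairs of unit covectors at $x_0$ with this sum. Hence $(x_0,\zeta)\notin\WF(R(x,x))$. But $R(x,x)=1-2\Pi'(x,x)$, and the wave front set of a constant lies in the zero section. Therefore
\begin{equation}\label{eq-trace}
(x_0,\zeta)\notin\WF\big(\Pi'(x,x)\big).
\end{equation}

(4) Let $\hat F$ be the semiclassical Fourier transform of $F$ on $\R^2$. Then
$$\Pi'(x,x)=\frac1{(2\pi h)^2}\iint e^{\frac ih(S_1(x,\sigma)+S_2(x,\sigma'))}\,a_1(x,\sigma)\,a_2(x,\sigma')\,\hat F(\sigma,\sigma')\,d\sigma\,d\sigma' .$$
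The mixed Hessian of the phase with respect to $x$ and $(\sigma,\sigma')$ has the columns $\partial_\sigma d_xS_1$ and $\partial_{\sigma'}d_xS_2$. At $(x_0,\sigma_1,\sigma_2)$ these are non-zero tangent vectors to the unit circle at $\xi_1$ and at $\xi_2$. They are linearly independent because $\xi_1$ and $\xi_2$ are.

So, if the supports of the $a_j$ are small, $F\mapsto\Pi'(x,x)$ is a Fourier integral operator associated with a local canonical transformation. This transformation maps the point $\omega=(0,0;\sigma_1,\sigma_2)$ of $T^*\R^2$ to $(x_0,\zeta)$, and the operator is elliptic there. It thus has a microlocal inverse, and \eqref{eq-trace} implies $\omega\notin\WF(F)$.

Finally, $\omega$ is the only point related to $\rho$ by the canonical relation of $E_1\otimes E_2$. Hence $\rho\notin\WF(\Pi')$. Together with \eqref{eq-same} this gives $\rho\notin\WF(\Pi)$. \qed

\end{document}
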